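\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{tm}{Theorem}[section]
\newtheorem{lem}[tm]{Lemma}
\newtheorem{rk}[tm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\ep{\varepsilon}
\def\vv{\langle v\rangle}
\def\M{\mathcal M}
\def\cL{\mathcal L}
\def\cK{\mathcal K}

\begin{document}

\title{Fourier's law and the Navier--Stokes--Fourier limit of the stationary Boltzmann equation in a slab with arbitrary wall data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the stationary Boltzmann equation between two parallel plates,
\[
\ep\,\xi\,\partial_xf=Q(f,f),\qquad 0<x<1,\quad v=(\xi,v_\perp)\in\R\times\R^2,
\]
where $f(x,v)$ is the distribution function of the gas and $\ep$ is the Knudsen number. The plates reflect diffusely, have temperatures $T_0,T_1$, and slide with velocities $U_0,U_1$. Esposito, Lebowitz and Marra derived the compressible Navier--Stokes--Fourier system from this problem when $|T_1-T_0|+|U_1-U_0|$ is small. We remove the smallness assumption for hard spheres and cutoff hard potentials. We first show that every solution obeying fixed, arbitrarily large bounds on its density, energy density and inverse collision rate lies within $O(\ep)$ of the Navier--Stokes--Fourier Maxwellian, uniformly up to the walls. It satisfies the laws of Fourier and Newton with error $O(\ep^2)$. We then show that exactly one such solution exists when $\ep$ is small. Finally, we extend both results to Maxwell's boundary condition.
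\end{abstract}

\section{Introduction}

A dilute gas with Knudsen number $\ep$ is described by the Boltzmann equation $\partial_tf+v\cdot\nabla_xf=\ep^{-1}Q(f,f)$. Here $Q(g,h)=Q^+(g,h)-\nu_gh$, with
\[
Q^+(g,h)(v)=\int_{\R^3}\int_{S^2}B\,g(v')h(v_*')\,d\sigma dv_*,\qquad
\nu_g(v)=\int_{\R^3}|v-v_*|^\gamma g(v_*)\,dv_*,
\]
and $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$. We assume that
\[
B=|v-v_*|^\gamma\,b(\cos\vartheta),\qquad 0<\gamma\le1,
\]
where $\vartheta$ is the angle between $v-v_*$ and $\sigma$, and $b$ is even, positive and bounded, with $\int_{S^2}b\,d\sigma=1$. Hard spheres correspond to $\gamma=1$ and constant $b$.

A basic problem of kinetic theory is to construct steady states that are kept out of equilibrium by walls, and to derive Fourier's law of heat conduction and Newton's law of friction for them (see \cite{BLR,EM,So}). We treat the classical case of two parallel plates, which includes plane heat transfer and plane Couette flow.

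Write $v=(\xi,v_\perp)$, $v_\perp=(v_2,v_3)$ and $\vv=(1+|v|^2)^{1/2}$. For $X=(p,w,\theta)\in(0,\infty)\times\R^2\times(0,\infty)$, let
\[
M_X(v)=\frac p\theta\,(2\pi\theta)^{-3/2}\exp\Big(-\frac{\xi^2+|v_\perp-w|^2}{2\theta}\Big)
\]
be the Maxwellian with pressure $p$, tangential velocity $w$ and temperature $\theta$. Given $T_0,T_1>0$ and $U_0,U_1\in\R^2$, put $W_i=M_{(\sqrt{2\pi T_i},U_i,T_i)}$, so that $\int_{\xi>0}\xi W_i\,dv=1$. The problem is
\begin{equation}\label{main}
\begin{cases}
\ep\,\xi\,\partial_xf=Q(f,f),&0<x<1,\\
f(0,v)=a_0[f]\,W_0(v),&\xi>0,\\
f(1,v)=a_1[f]\,W_1(v),&\xi<0,
\end{cases}
\end{equation}
where $a_0[f]=\int_{\xi<0}|\xi|f(0,v)\,dv$ and $a_1[f]=\int_{\xi>0}\xi f(1,v)\,dv$. A \emph{solution} is required to be nonnegative, to be Lipschitz in $x$ for almost every $v$, and to have $\vv^qf$ bounded for every $q$. Its \emph{mass} is $\iint f\,dv\,dx$.

To describe the expected limit, set
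\[
\cL_N\phi=\iint B\,N(v_*)\big(\phi(v)+\phi(v_*)-\phi(v')-\phi(v'_*)\big)\,d\sigma dv_*,\qquad M=M_{(1,0,1)},\qquad \cL=\cL_M.
\]
Let $A_1=\frac12\xi(|v|^2-5)$, $A_2=\xi v_2$ and $A_3=\xi v_3$. Let $\hat A_j$ be the solution of $\cL\hat A_j=A_j$ orthogonal to $1,v,|v|^2$ in $L^2(M\,dv)$. The heat conductivity and the viscosity are
\[
\kappa(\theta)=\kappa_0\theta^\ell,\quad\mu(\theta)=\mu_0\theta^\ell,\qquad
\ell=1-\frac\gamma2,\quad\kappa_0=\int A_1\hat A_1M\,dv>0,\quad\mu_0=\int A_2\hat A_2M\,dv>0.
\]
The Navier--Stokes--Fourier problem with unit mass and constant pressure $\bar p$ is
\begin{equation}\label{NS}
\begin{cases}
(\mu(\bar\theta)\bar w')'=0,\qquad(\kappa(\bar\theta)\bar\theta'+\mu(\bar\theta)\bar w\cdot\bar w')'=0,\qquad\bar p\int_0^1\bar\theta^{-1}dx=1,\\
(\bar w,\bar\theta)(0)=(U_0,T_0),\qquad(\bar w,\bar\theta)(1)=(U_1,T_1).
\end{cases}
\end{equation}
It is classical that \eqref{NS} has exactly one solution. Indeed, let $Z(w,\theta)=(\mu_0w,\ \kappa_0\theta+\frac12\mu_0|w|^2)$ and $Z_i=Z(U_i,T_i)$. The equations say that $\bar J:=-\bar\theta^\ell\,\frac d{dx}Z(\bar w,\bar\theta)$ is constant, so $Z$ runs through the segment from $Z_0$ to $Z_1$. Hence $(\bar w,\bar\theta)(x)=(U(s),T(s))$, where
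\[
U(s)=(1-s)U_0+sU_1,\qquad T(s)=(1-s)T_0+sT_1+\frac{\mu_0}{2\kappa_0}s(1-s)|U_1-U_0|^2,
\]
and $s$ is determined by $F(s)=xF(1)$, with $F(s)=\int_0^sT(s')^\ell\,ds'$.

The closest earlier results on \eqref{main} are the following.

\smallskip
\noindent(i) Arkeryd and Nouri \cite{AN} constructed $L^1$ solutions with diffuse reflection and prescribed weighted mass, without smallness assumptions. Their theorem does not describe the limit $\ep\to0$.

\smallskip
\noindent(ii) Esposito, Lebowitz and Marra \cite{ELM1,ELM2} constructed solutions converging to $M_{(\bar p,\bar w,\bar\theta)}$ when $|T_1-T_0|$ and $|U_1-U_0|$ are sufficiently small. They also allowed a small tangential force and obtained higher order corrections. Duan, Liu, Yang and Zhang \cite{DLYZ} justified the temperature jump condition in the same regime.

\smallskip
The related theories are perturbative as well. See \cite{DLY} for Couette flow, \cite{HW} for boundary layers, \cite{EGKM1,EGKM2,OW} for general domains, and \cite{EGMW} for the ghost effect. These proofs linearize about a Maxwellian and use smallness to absorb the terms produced by the variation of the data. For large data there is a further obstacle: if $T_1\ge2T_0$, then $W_1$ does not belong to $L^2(W_0^{-1}dv)$. To our knowledge, the derivation of \eqref{NS} from \eqref{main} for arbitrary wall data has remained open since \cite{ELM2}, even for plates at rest. The purpose of this paper is to give that derivation.

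For $g=g(v)\ge0$ let
\[
\cK(g)=\max\Big\{\int\vv^2g\,dv,\ \Big(\int\nu_g\,g\,dv\Big)^{-1}\Big\},
\]
and for $g=g(x,v)$ let $\cK(g)=\sup_x\cK(g(x,\cdot))$. We call a solution \emph{$K$-admissible} if $\cK(f)\le K$. This bounds the density and the energy density from above and the collision rate from below. It does not require $f$ to be near a Maxwellian. In all the theorems below, $T_0,T_1,U_0,U_1$ are arbitrary.

\medskip
\noindent{\bf Theorem A.} {\it For all $K\ge1$ and $m\ge0$ there is $C$ with the following property. If $0<\ep\le1$ and $f$ is a $K$-admissible solution of \eqref{main} with mass one, then
\begin{equation}\label{A1}
\big|f(x,v)-M_{(\bar p,\bar w(x),\bar\theta(x))}(v)\big|\le C\ep\vv^{-m}\quad\text{on }[0,1]\times\R^3.
\end{equation}
Moreover, with $u=\int vf\,dv\big/\int f\,dv$, we have on $[0,1]$
\begin{equation}\label{A2}
\Big|\frac12\int\xi|v-u|^2f\,dv+\ep\,\kappa(\bar\theta)\bar\theta'\Big|+\Big|\int\xi v_\perp f\,dv+\ep\,\mu(\bar\theta)\bar w'\Big|\le C\ep^2.
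\end{equation}}

\begin{rk}
\begin{itemize}
\item[(i)] Estimate \eqref{A2} contains the laws of Fourier and Newton. For hard spheres between plates at rest, the heat flux is $\frac23\ep\kappa_0(T_0^{3/2}-T_1^{3/2})+O(\ep^2)$, whatever the ratio $T_0/T_1$.
\item[(ii)] The rate in \eqref{A1} is optimal for $m>6$, unless the two walls have the same data. Indeed, both fluxes in \eqref{A2} vanish for the Maxwellian, while at least one of them is of exact order $\ep$ for $f$.
\end{itemize}
\end{rk}

Our second theorem provides the solutions to which Theorem A applies.

\medskip
\noindent{\bf Theorem B.} {\it There is $K_0$ such that, for each $K\ge K_0$, there is $\ep_K>0$ with the following property. If $0<\ep<\ep_K$, then \eqref{main} has exactly one $K$-admissible solution with mass one. It satisfies $f\le\Lambda e^{-\beta|v|^2}$, where $\Lambda,\beta>0$ do not depend on $\ep$.}

\begin{rk}
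\begin{itemize}
\item[(i)] Theorems A and B together give, with no hypothesis on the wall data, a family of solutions of \eqref{main} converging to the solution of \eqref{NS}.
\item[(ii)] Any other family of solutions with mass one must have $\cK(f)\to\infty$ as $\ep\to0$. We do not exclude such degenerating families, and we do not treat external forces.
\end{itemize}
\end{rk}

The results extend to walls that reflect part of the molecules specularly.

\medskip
\noindent{\bf Theorem C.} {\it Theorems A and B hold for Maxwell's boundary condition with any fixed accommodation coefficient $\alpha\in(0,1]$} (defined in Section 5).

\medskip
Our starting point is the method by which Salako and Shen \cite{SS} constructed traveling waves of a chemotaxis system that has no comparison principle. They freeze the nonlocal terms at a function lying under an explicit barrier, and they bound these terms pointwise by the barrier itself. The local damping then makes the barrier a super-solution of all the frozen equations at once, and Schauder's theorem applies. Here the nonlocal term is $Q^+(g,g)$, the damping is $\nu_gf$, and the barrier is $\Lambda\vv^{-q}e^{-\beta|v|^2}$. For each $K$, one such barrier works for all $g$ with $\cK(g)\le K$ and for all $\ep$. This takes the place of smallness.

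Under the barrier, the entropy production controls the squared distance to a local Maxwellian. Since the total entropy production is at most linear in the fluxes, the fluxes are $O(\ep)$, and Theorem A follows. Theorem A in turn improves the bound on $\cK(f)$. We use this gain to close the fixed point argument, by letting the wall data of the frozen problem depend on $\cK(g)$.

Several ingredients have a history. Pointwise bounds for $Q^+$ go back to Carleman \cite{Ca} and Arkeryd \cite{Ar}, and bounds conditional on macroscopic quantities appear in \cite{GPV,IMS}. The compactness of $Q^+$ is due to Lions \cite{Li}. The use of entropy production and of $\sqrt f$ in fluid limits comes from \cite{BGL,GSR}, and the wall entropy inequality from \cite{DG}. Lemma \ref{linear} combines the half-space energy argument of \cite{BCN} with a passage between polynomial and Gaussian weights in the spirit of \cite{GMM}.

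Section 2 constructs the barrier. Theorem A is proved in Section 3, Theorem B in Section 4, and Theorem C in Section 5.

\section{Super-solutions}

This section provides a common super-solution for the frozen equations
\begin{equation}\label{frozen}
\ep\,\xi\,\partial_xf+\nu_gf=Q^+(g,g).
\end{equation}
Inequalities between functions are meant for all $x$ and almost all $v$. All constants in the paper are uniform for wall data in compact sets. We write $\varphi_q=\vv^{-q}$, always with $q\ge8$.

For fixed $v$ with $\xi\ne0$, an integrating factor gives the following \emph{comparison principle}. Let $z$ be bounded on an interval and satisfy $\xi z'+nz\le n\Phi$, where $n\ge0$ is bounded and $\Phi$ is a number. Suppose that $z\le\Phi$ at the end where particles of velocity $v$ enter, or that this end is at infinity and $\inf n>0$. Then $z\le\Phi$.

Let $\cK(g)\le K$ and $\rho=\int g\,dv$. The subadditivity of $t\mapsto t^\gamma$ gives $K^{-1}\le\int\nu_gg\le2\rho\,\nu_g(v)$ for every $v$, and also $\nu_g(v)\ge\rho|v|^\gamma-K$. Since $\rho\le K$ and $\nu_g(0)\le K$, both $\rho$ and $\nu_g$ are at least $1/(2K^2)$. Therefore
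\begin{equation}\label{nu}
\nu_g(v)\ge c_K\vv^\gamma\quad\text{for some }c_K>0.
\end{equation}

\begin{tm}\label{barrier}
For every $K\ge1$ there are $q,\Lambda,\beta>0$, independent of $\ep$, such that $\Phi=\Lambda\varphi_qe^{-\beta|v|^2}$ has the following properties.
\begin{itemize}
\item[(1)] We have $KW_i\le\frac12\Phi$ for $i=0,1$. If $0\le g\le\Phi$ and $\cK(g)\le K$, then $Q^+(g,g)\le\frac12\nu_g\Phi$, so that $\Phi$ is a super-solution of \eqref{frozen}.
\item[(2)] Every $K$-admissible solution of \eqref{main} satisfies $f\le\Phi$.
\end{itemize}
\end{tm}

The proof rests on pointwise estimates for $Q^+$, which is symmetric because $b$ is even. Carleman's representation \cite{Ca} reads
\begin{equation}\label{Carl}
Q^+(g,h)(v)=4\int_{\R^3}\frac{g(v+z)}{|z|}\int_{z^\perp}b\Big(\frac{|z'|^2-|z|^2}{|z'|^2+|z|^2}\Big)\frac{h(v+z')}{(|z|^2+|z'|^2)^{(1-\gamma)/2}}\,dz'dz.
\end{equation}
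Let $\mathcal FG(\omega)$ be the mean of $G$ over the great circle $S^2\cap\omega^\perp$. By the Funk--Hecke formula, $\mathcal F$ multiplies spherical harmonics of degree $l$ by the Legendre value $P_l(0)$, which tends to $0$. Thus $\mathcal F$ is compact on $L^2(S^2)$. In polar coordinates \eqref{Carl} becomes
\begin{equation}\label{polar}
Q^+(g,h)(v)=\int_0^\infty\!\!\int_0^\infty k(t,t')\big(g(v+t\,\cdot),\mathcal F[h(v+t'\,\cdot)]\big)_{L^2(S^2)}dt\,dt',\qquad0\le k\le C(tt')^{\frac{1+\gamma}2}.
\end{equation}

\begin{lem}\label{gain}
\begin{itemize}
\item[(i)] $Q^+(\varphi_q,\varphi_q)\le C_q\vv^\gamma\varphi_q$.
\item[(ii)] Let $\eta>0$ and let $\Gamma$ be a Gaussian. For every sufficiently large $q$ there is $R$ such that $Q^+(\Gamma,\varphi_q)\le\eta\vv^\gamma\varphi_q$ for $|v|\ge R$.
\item[(iii)] Let $\eta,K>0$. There are $q$ and $\Lambda_0$ such that $Q^+(g,g)\le\eta\vv^\gamma\Lambda\varphi_q$ whenever $\Lambda\ge\Lambda_0$, $0\le g\le\Lambda\varphi_q$ and $\int\vv^2g\le K$.
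\end{itemize}
\end{lem}

\begin{proof}
Let $0\le g\le\Lambda\varphi_q$ and $\int\vv^2g\le K$, with any $\Lambda>0$. Fix $v$ and put $G(\omega)=\int_0^\infty g(v+t\omega)t^{(1+\gamma)/2}dt$. By \eqref{polar} and the Cauchy--Schwarz inequality,
\begin{equation}\label{GG}
Q^+(g,g)(v)\le C(G,\mathcal FG),\qquad\|G\|_{L^2}^2\le\|g\|_{L^1}\sup_\omega\int_0^\infty g(v+t\omega)t^{\gamma-1}dt.
\end{equation}

Suppose first that $|v|\ge1$. Let $g_1$ be the restriction of $g$ to the ball of radius $|v|/\sqrt q$ about the origin, and let $g_2=g-g_1$. Since $|v|^2\le|v'|^2+|v_*'|^2$, we have $Q^+(g_1,g_1)(v)=0$. If $v+z$ lies in this ball, then $|z|\ge|v|/2$, and the distance $d$ from the origin to the plane $v+z^\perp$ satisfies $d^2\ge(1-1/q)|v|^2$. The integral of $\varphi_q$ over that plane is
\[
\frac{2\pi}{q-2}(1+d^2)^{1-q/2}\le\frac{4\pi}{q-2}\vv^{2-q}.
\]
So \eqref{Carl} gives, with $C$ independent of $q$,
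\begin{equation}\label{g1}
Q^+(g_1,\varphi_q)(v)\le\frac Cq\|g\|_{L^1}\vv^{\gamma-q}.
\end{equation}
Next, $\|g_2\|_{L^1}\le qK|v|^{-2}$. Splitting at $t=2|v|$ shows that $\int_0^\infty g_2(v+t\omega)t^{\gamma-1}dt\le C_q\Lambda\vv^{\gamma-q}$. We apply \eqref{GG} to $g_2$ and add the terms to get
\begin{equation}\label{large}
Q^+(g,g)(v)\le K\Big(\frac Cq+\frac{C_q}{|v|^2}\Big)\Lambda\vv^{\gamma-q},\qquad|v|\ge1.
\end{equation}

Suppose now that $|v|\le R$. Then $\|G\|_{L^2}^2\le C_{q,R}K\Lambda$. Splitting at $|z|=\Lambda^{-1/3}$ gives
\[
\|G\|_{L^1}=\int g(v+z)|z|^{\frac{\gamma-3}2}dz\le C(1+K)\Lambda^{\frac{3-\gamma}6}.
\]
For each $\delta>0$, only finitely many $|P_l(0)|$ exceed $\delta$. Hence $(G,\mathcal FG)\le\delta\|G\|_{L^2}^2+C_\delta\|G\|_{L^1}^2$, and
\begin{equation}\label{small}
Q^+(g,g)(v)\le C_{q,R}\,\delta K\Lambda+C_\delta(1+K)^2\Lambda^{1-\gamma/3},\qquad|v|\le R.
\end{equation}

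Part (i) follows from \eqref{large} and \eqref{small} with $g=\varphi_q$. For (iii), choose $q$ and then $R$ in \eqref{large}, and afterwards $\delta$ and then $\Lambda_0$ in \eqref{small}. For (ii), split $\Gamma=\Gamma_1+\Gamma_2$ in the same way as $g$. Use \eqref{g1} for $\Gamma_1$. For $\Gamma_2$, use (i) and the fact that $\sup(\Gamma_2/\varphi_q)\to0$ as $|v|\to\infty$.
\end{proof}

\begin{lem}\label{weak}
Suppose that $|g_n|,|h_n|\le C\varphi_q$, that $g_n\rightharpoonup g$ and $h_n\rightharpoonup h$ in $L^2(\R^3)$, and that $v_n\to v$. Then $Q^+(g_n,h_n)(v_n)\to Q^+(g,h)(v)$ and $\nu_{g_n}(v_n)\to\nu_g(v)$.
\end{lem}

\begin{proof}
In \eqref{polar}, the contribution of $(t,t')\notin[\delta,1/\delta]^2$ tends to $0$ with $\delta$, uniformly in $n$. The rest is the bilinear form of a compact operator on $L^2([\delta,1/\delta]\times S^2)$, namely the tensor product of a Hilbert--Schmidt operator with $\mathcal F$. It is evaluated at the weakly convergent sequences $g_n(v_n+\cdot)$ and $h_n(v_n+\cdot)$, so it converges. The assertion about $\nu$ is immediate.
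\end{proof}

\begin{proof}[Proof of Theorem \ref{barrier}]
Take $q,\Lambda_0$ from Lemma \ref{gain}(iii), with $\eta=c_K/2$ and with $K+1$ in place of $K$. Choose $\Lambda\ge\Lambda_0$ so that $KW_i\le\frac12\Phi$ for all small $\beta$. Then fix a small $\beta\le\ln2$ such that
\[
\int\vv^2\Lambda\varphi_q\,(1-e^{-\beta|v|^2})\,dv\le1.
\]
For $0\le n\le\infty$ let $E_n=e^{\beta\min\{|v|^2,n\}}$ and $\Phi_n=\Lambda\varphi_q/E_n$. Suppose that $0\le g\le\Phi_n$ and $\cK(g)\le K$. Then $E_ng\le\Lambda\varphi_q$ and $\int\vv^2E_ng\le K+1$. Since $E_n(v)\le E_n(v')E_n(v_*')$, the lemma and \eqref{nu} give
\begin{equation}\label{Phin}
Q^+(g,g)\le E_n^{-1}Q^+(E_ng,E_ng)\le\tfrac12\nu_g\Phi_n.
\end{equation}
The case $n=\infty$ proves (1).

Let $f$ be a $K$-admissible solution, so that $a_i[f]\le K$. Put $\Lambda'=\sup f/\varphi_q$. If $\Lambda'>\Lambda$, then Lemma \ref{gain}(iii) and the comparison principle give $f\le\frac12\Lambda'\varphi_q$, which is impossible. Hence $f\le\Phi_0$. By \eqref{Phin} and comparison, $f\le\Phi_n$ implies $f\le\frac12\Phi_n\le\Phi_{n+1}$. Part (2) follows by induction.
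\end{proof}

\section{Hydrodynamic limit}

Here we prove Theorem A, by way of an estimate that holds whatever the mass. Fix $K$ and the barrier $\Phi$ of Theorem \ref{barrier}. We use the variable $y=x/\ep\in[0,L]$, where $L=1/\ep$, and the norm $\|z\|_m=\sup\vv^m|z|$, taken over all variables of $z$.

Let $\mathcal A$ be the set of $g=g(v)$ with $0\le g\le\Phi$, $\cK(g)\le K$ and $\int\xi g=0$. For $g\in\mathcal A$ define $X[g]=(p,w,\theta)$ by
\begin{equation}\label{Xdef}
(p,\ pw,\ 3p\theta)=\int(\xi^2,\ \xi^2v_\perp,\ \xi^4)\,g\,dv.
\end{equation}
We use these moments because the equation controls their $y$-derivatives. Since $M_{(p,w,\theta)}$ has the same moments,
\begin{equation}\label{chi}
\int\chi\,(g-M_{X[g]})\,dv=0,\qquad\text{where }\chi=(\xi,\xi^2,\xi^2v_\perp,\xi^4).
\end{equation}
The set $\mathcal A$ is weakly compact in $L^2$ and does not contain $0$. Hence $X[g]$ stays in a compact convex set $\mathcal C\subset(0,\infty)\times\R^2\times(0,\infty)$.

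Let $f$ be a $K$-admissible solution. By the conservation laws, $\int\xi f\,dv$, $\int\xi^2f\,dv$ and
\[
J=J[f]=(\Pi,E):=\int\xi\,\big(v_\perp,\tfrac12|v|^2\big)f\,dv
\]
do not depend on $y$. The first of these vanishes by the boundary conditions, so $f(y)\in\mathcal A$. Put
\[
X(y)=X[f(y)],\qquad\M=M_{X(y)},\qquad r=f-\M.
\]
Then $X$ is Lipschitz, $p$ is constant, and $J[r]=J$. The mismatches at the walls are
\[
\zeta_i=\big(a_i[f]\sqrt{2\pi T_i},\,U_i,\,T_i\big)-X(iL),\qquad i=0,1.
\]
Let $\nabla$ denote the gradient in $X$, and let $\mathsf L_Nz=2Q^+(z,N)-\nu_Nz-\nu_zN$. Problem \eqref{main} becomes
\begin{equation}\label{req}
\begin{cases}
\xi\partial_yr+\xi X'\cdot\nabla\M=\mathsf L_\M r+Q(r,r),\qquad\int\chi r\,dv=0,\\
r=M_{X(iL)+\zeta_i}-M_{X(iL)}\quad\text{for entering velocities at }y=iL.
\end{cases}
\end{equation}

\begin{tm}\label{apriori}
For every sufficiently large $m$ there are $C,\ep_1>0$ such that, if $\ep\le\ep_1$, every $K$-admissible solution of \eqref{main} satisfies
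\begin{gather}
\mathcal N:=\|r\|_m+\sup|X'|+|\zeta_0|+|\zeta_1|\le C\ep,\label{N}\\
\sup_y\big|(w,\theta)(y)-(\bar w,\bar\theta)(\ep y)\big|+|\ep^{-1}J-\bar J|\le C\ep.\label{macro}
\end{gather}
\end{tm}

We use the following classical facts \cite{Gr,CIP}. A nonzero $g\ge0$ with finite mass and energy that satisfies $g'g_*'=gg_*$ almost everywhere is a Maxwellian. For a Maxwellian $N$,
\[
\int\phi\,\mathsf L_Nz=-\int z\,\cL_N\phi,\qquad\int N\phi\,\cL_N\phi=\frac14\iiint BNN_*(\phi'+\phi'_*-\phi-\phi_*)^2.
\]
The kernel of $\cL_N$ is spanned by $1,v,|v|^2$. On its orthogonal complement in $L^2(N\,dv)$, the last form is at least $c\int\vv^\gamma\phi^2N$. Finally, the operator $\mathcal G\phi=\iint BM_*(\phi_*+\phi'+\phi_*')\,d\sigma dv_*$ is compact on $L^2(M\,dv)$ and bounded from that space to $L^\infty_{\rm loc}$.

For $N=M_X$, the kernel of $\cL_N$ is also spanned by $\xi$ and the components of $\nabla N/N$. The Jacobian of $X\mapsto(p,pw,3p\theta)$ is invertible, so $\phi\mapsto\int\chi\phi N$ is injective on the kernel. Consequently, uniformly for $X\in\mathcal C$,
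\begin{equation}\label{gap}
\int\vv^\gamma\phi^2N\le C\int N\phi\,\cL_N\phi+C\Big|\int\chi\phi N\Big|^2.
\end{equation}

The first three lemmas show that $\mathcal N$ is small. They use
\[
D(g)=\iiint B\big(\sqrt{g'g'_*}-\sqrt{gg_*}\big)^2d\sigma dv_*dv.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{QD}
\int\vv^3|Q(g,g)|\,dv\le C\sqrt{D(g)}\qquad\text{if }0\le g\le\Phi.
\end{equation}

\begin{lem}\label{entropy}
Let $\lambda\ge0$, and let $f$ solve \eqref{main} with $\lambda Q$ in place of $Q$. Then
\[
\lambda\int_0^LD(f)\,dy\le\frac{E-U_1\cdot\Pi}{T_1}-\frac{E-U_0\cdot\Pi}{T_0}.
\]
\end{lem}

\begin{proof}
Let $H(y)=\int\xi f\ln f\,dv$ and $f_\delta=f+\delta M$. Since $|\ln f_\delta|\le C(|\ln\delta|+|v|^2)$ for small $\delta$,
\[
\frac d{dy}\int\xi f_\delta\ln f_\delta=\lambda\int Q(f_\delta,f_\delta)\ln f_\delta+O(\delta|\ln\delta|)\le-\lambda D(f_\delta)+O(\delta|\ln\delta|).
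\]
Here we used $(s-t)\ln(s/t)\ge4(\sqrt s-\sqrt t)^2$. Fatou's lemma gives $\lambda\int_0^LD(f)\le H(0)-H(L)$.

Let $N=a_0[f]W_0$. At $y=0$, the nonnegative function $f\ln(f/N)-f+N$ vanishes for $\xi>0$. Its integral against $\xi$ is therefore nonpositive. As $\int\xi f=\int\xi N=0$, this means that $H(0)\le-(E-U_0\cdot\Pi)/T_0$. If $a_0[f]=0$, then $f(0)=0$ and this inequality is trivial. In the same way $H(L)\ge-(E-U_1\cdot\Pi)/T_1$.
\end{proof}

\begin{lem}\label{coercive}
There is $C$ such that $\big\|\sqrt g-\sqrt{M_{X[g]}}\big\|_{L^2}^2\le CD(g)$ for all $g\in\mathcal A$.
\end{lem}

\begin{proof}
Suppose not. Then there are $g_n\in\mathcal A$ such that $h_n=\sqrt{g_n}-\sqrt{N_n}\ne0$ and $D(g_n)=o(\|h_n\|_{L^2}^2)$, where $N_n=M_{X[g_n]}$. In particular $D(g_n)\to0$. We may assume that $g_n\rightharpoonup g\in\mathcal A$. By Lemma \ref{weak} and \eqref{QD}, the functions
\[
g_n=\nu_{g_n}^{-1}\big(Q^+(g_n,g_n)-Q(g_n,g_n)\big)
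\]
converge almost everywhere along a subsequence. Fatou's lemma gives $D(g)=0$, so $g=M_{X[g]}$. By dominated convergence, $\vv^4h_n\to0$ in $L^2$.

Drop the index $n$. Put $\phi=h/\sqrt N$ and $d^2=\int\vv^\gamma h^2$. We have
\[
\sqrt{g'g_*'}-\sqrt{gg_*}=\sqrt{NN_*}\,(\phi'+\phi_*'-\phi-\phi_*)+(h'h_*'-hh_*).
\]
The last bracket has norm at most $C\|h\|_{L^2}\,d=o(d)$ in $L^2(B\,d\sigma dv_*dv)$. Hence $\int N\phi\,\cL_N\phi=o(d^2)$. Moreover, \eqref{chi} gives $2\int\chi\phi N=-\int\chi h^2=o(d)$. Now \eqref{gap} yields $d^2=o(d^2)$, a contradiction.
\end{proof}

\begin{lem}\label{rough}
We have $|J|\le C\ep$. For each $m$, $\mathcal N\to0$ as $\ep\to0$, uniformly over $K$-admissible solutions.
\end{lem}

\begin{proof}
Since $r=(\sqrt f-\sqrt\M)(\sqrt f+\sqrt\M)$, Lemma \ref{coercive} gives $\int\vv^3|r|\,dv\le C\sqrt{D(f)}$ at every $y$. Recall that $J=J[r]$ is constant. With Lemma \ref{entropy} we get
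\[
L|J|^2\le C\int_0^LD(f)\,dy\le C|J|.
\]
Thus $|J|\le C\ep$ and $\int_0^LD(f)\,dy\le C\ep$.

By \eqref{Xdef} and the equation, $X'$ is a combination of moments of $Q(f,f)$ of order at most three. So \eqref{QD} gives $|X'|+\int|\xi\partial_yr|\,dv\le C\sqrt{D(f)}$. Averaging over a unit interval containing $y$, we find $\int|\xi r(y,v)|\,dv\le C\sqrt\ep$ for every $y\in[0,L]$.

Now $|r|$ lies under a fixed Gaussian. Hence $r(y)\to0$ in $L^2$ and in every polynomially weighted $L^1$ space, uniformly in $y$. Since $Q(\M,\M)=0$, it follows that $\sup|X'|\to0$. The moments \eqref{Xdef} of $M_X$ are twice its moments over $\{\xi>0\}$, or over $\{\xi<0\}$. So the boundary conditions in \eqref{req} give $\zeta_i\to0$. Finally,
\[
\xi\partial_yr+\nu_fr=Q^+(r,f+\M)-\nu_r\M-\xi X'\cdot\nabla\M.
\]
By Lemma \ref{weak}, the right side tends to $0$ uniformly in $y$ and for bounded $v$. So do the entering values of $r$. The comparison principle and the Gaussian bound give $\|r\|_m\to0$.
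\end{proof}

The next lemma will give both the sharp rate and uniqueness.

\begin{lem}\label{linear}
For every sufficiently large $m$ there are $C,\delta>0$ with the following property. Let $L\ge1/\delta$, let $X:[0,L]\to\mathcal C$ be Lipschitz with $|X'|\le\delta$, and let $\M=M_{X(y)}$. Suppose that $\|z\|_m<\infty$, $Y\in L^\infty(0,L;\R^4)$, $\zeta_0,\zeta_1\in\R^4$, and
\begin{equation}\label{zeq}
\begin{cases}
\xi\partial_yz+\xi Y\cdot\nabla\M=\mathsf L_\M z+S,\qquad\int\chi z\,dv=0,\\
z=\zeta_i\cdot\nabla\M+S_i\quad\text{for entering velocities at }y=iL.
\end{cases}
\end{equation}
Then
\[
\|z\|_m+\sup|Y|+|\zeta_0|+|\zeta_1|\le C\mathcal S,\qquad\mathcal S:=\|S\|_{m-\gamma}+\|S_0\|_m+\|S_1\|_m+\sup_y|J[z]|.
\]
\end{lem}

\begin{proof}
Choose a Gaussian $\Gamma$ with $\|N\|_\infty^{1/2}\sqrt N\le\Gamma$ for all $N=M_X$, $X\in\mathcal C$. Then $N\le\Gamma$. Also $\sqrt{N'}\,N_*'\le\sqrt N\,\Gamma'_*$, because $N'N_*'=NN_*$. By Lemma \ref{gain}(ii), for large $m$ there is $R$ such that
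\begin{equation}\label{two}
2Q^+(\psi,N)\le\tfrac12\nu_N\psi\quad\text{for }|v|\ge R,\qquad\text{if }\psi=\varphi_m\text{ or }\psi=\varphi_m\sqrt N.
\end{equation}
Testing \eqref{zeq} with $\xi$, $\xi v_\perp$ and $\xi^3$ gives
\begin{equation}\label{Y}
(Y\cdot\nabla)(p,pw,3p\theta)=\int(\xi,\xi v_\perp,\xi^3)(\mathsf L_\M z+S)\,dv.
\end{equation}
The components of $\nabla\M$ are linearly independent on each half-space. Hence $\sup|Y|+|\zeta_0|+|\zeta_1|\le C(\|z\|_m+\mathcal S)$, and it is enough to bound $\|z\|_m$. If this is impossible, there is a sequence of problems with $\delta_n\to0$, $\|z_n\|_m=1$ and $\mathcal S_n\to0$.

\smallskip
\noindent{\bf Step 1.} We show that $z_n(y_n,\cdot)\rightharpoonup0$ for every choice of $y_n\in[0,L_n]$.

It suffices to show this along a subsequence of any given subsequence. If $y_n$ stays at bounded distance from a wall, we may assume that this wall is $y=0$, after reflecting $y$ and $\xi$. Otherwise we move the origin to $y_n$. The intervals then tend to $[0,\infty)$ or to $\R$. Since $|\xi\partial_yz_n|\le C\vv^\gamma\varphi_m$, the maps $y\mapsto z_n(y)\in L^2$ are equicontinuous. Along a subsequence, $z_n(y)\rightharpoonup z(y)$ locally uniformly in $y$, the $Y_n$ converge weakly-$*$, the $\zeta_{0,n}$ converge, and $\M_n$ tends to a Maxwellian $N$ independent of $y$. The limit satisfies $|z|\le\varphi_m$ and solves \eqref{zeq} with $\M=N$ and $\mathcal S=0$. We must show that $z=0$.

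We first improve the decay of $z$. The equation gives
\[
|\xi\partial_yz+\nu_Nz|\le2Q^+(|z|,N)+C\vv^3N.
\]
Choose $C_1$ so that the last term is at most $\frac12C_1\nu_N\varphi_m\sqrt N$. Enlarge it so that $|z|\le C_1\varphi_m\sqrt N$ for $|v|\le R$, and for entering velocities at the wall if there is one. By \eqref{two} and comparison, the bound $|z|\le\varphi_m(C_1\sqrt N+t)$ implies the same bound with $t/2$ in place of $t$. It holds for $t=1$, so $|z|\le C_1\varphi_m\sqrt N$.

Thus $\mathcal I(y)=\frac12\int\xi z^2N^{-1}dv$ is bounded. Since $\int\xi z=0$ and $J[z]=0$, we have $\int\xi z\,\nabla N/N=0$. Multiplying the equation by $z/N$ and using \eqref{gap}, we obtain
\[
\mathcal I'\le-c\int z^2N^{-1}dv,\qquad\text{while}\qquad|\mathcal I|\le C\Big(\int z^2N^{-1}dv\Big)^{1/2}.
\]
Hence $\mathcal I$ is nonincreasing and tends to $0$ at each infinite end. In the half-line case, $\nabla N$ is even in $\xi$, so
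\begin{equation}\label{I0}
\mathcal I(0)=\frac12\int\xi\,(z(0)-\zeta_0\cdot\nabla N)^2N^{-1}dv\le0
\end{equation}
by the boundary condition. In both cases $\mathcal I\equiv0$, and therefore $z=0$.

\smallskip
\noindent{\bf Step 2.} We reach a contradiction.

By Step 1 and \eqref{Y}, $\zeta_{i,n}\to0$ and $\sup|Y_n|\to0$. By Step 1 and Lemma \ref{weak}, $Q^+(z_n,\M_n)$ and $\nu_{z_n}$ tend to $0$ uniformly in $y$ and for bounded $v$. Using \eqref{two} for $|v|\ge R$, we find
\[
|\xi\partial_yz_n+\nu_{\M_n}z_n|\le\big(\tfrac12+o(1)\big)\nu_{\M_n}\varphi_m.
\]
The entering values of $z_n$ are $o(1)\varphi_m$. Comparison gives $\|z_n\|_m\le\frac12+o(1)$, although $\|z_n\|_m=1$.
\end{proof}

Two more lemmas are needed to identify the limit.

\begin{lem}\label{CE}
The functions $\hat A_j$ and their weak derivatives of order at most two grow at most polynomially.
\end{lem}

\begin{proof}
Let $k>2$. We first show that
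\begin{equation}\label{poly}
\|\phi\|_{L^2(M)}\le1\ \text{ and }\ |\cL\phi|\le\vv^k\quad\text{imply}\quad|\phi|\le C_k\vv^k.
\end{equation}
We have $\nu_M|\phi|\le\vv^k+\mathcal G|\phi|$, so $\phi$ is locally bounded. By dominated convergence,
\[
\lim_{|v|\to\infty}\frac{\mathcal G(\langle\cdot\rangle^k)(v)}{\nu_M(v)\vv^k}=\int_{S^2}b\,\Big(\cos^k\frac\vartheta2+\sin^k\frac\vartheta2\Big)d\sigma<1.
\]
Let $\mathcal G_R=\mathbf 1_{|v|>R}\,\nu_M^{-1}\mathcal G$. For large $R$ there is $c<1$ with $\mathcal G_R\vv^k\le c\vv^k$. Since $\mathcal G$ is compact, we may also assume that $\mathcal G_R$ has norm at most $c$ on $L^2(M)$. Iterating the inequality $|\phi|\le C\vv^k+\mathcal G_R|\phi|$ proves \eqref{poly}. In particular $|\hat A_j|\le C\vv^3$.

Now suppose that $\phi$ and $\nabla_v\cL\phi$ grow at most polynomially. For $|a|\le1$, let the subscript $a$ denote translation by $a$. Galilean invariance gives
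\[
\cL(\phi_a-\phi)=(\cL\phi)_a-\cL\phi-\cL_{M_a-M}\phi_a=O(|a|\vv^k)
\]
for some $k>2$. The projection of $\phi_a-\phi$ on the kernel of $\cL$ is $O(|a|)$, as one sees by moving the translation onto the other factor. The spectral gap and \eqref{poly} then give $|\phi_a-\phi|\le C|a|\vv^k$. We apply this first to $\hat A_j$. We then apply it to each first derivative $\partial\hat A_j$, which satisfies $\cL\partial\hat A_j=\partial A_j-\cL_{\partial M}\hat A_j$.
\end{proof}

Given a continuous pair $(w,\theta):[0,1]\to\R^2\times(0,\infty)$ and $\hat J\in\R^3$, define the \emph{defects}
\[
e(x)=Z(w,\theta)(x)-Z_0+\hat J\int_0^x\theta^{-\ell},\qquad e_1=Z_1-Z_0+\hat J\int_0^1\theta^{-\ell}.
\]
They vanish for $(\bar w,\bar\theta,\bar J)$.

\begin{lem}\label{stable}
There are $C,\delta>0$ such that any two triples whose defects are at most $\delta$ satisfy
\[
\sup|(w,\theta)-(\tilde w,\tilde\theta)|+|\hat J-\tilde{\hat J}|\le C\Delta,\qquad\Delta:=\sup|e-\tilde e|+|e_1-\tilde e_1|.
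\]
\end{lem}

\begin{proof}
Let $I=\int_0^1\theta^{-\ell}$ and $s(x)=I^{-1}\int_0^x\theta^{-\ell}$. Then
\[
I\hat J=Z_0-Z_1+e_1,\qquad Z(w,\theta)=(1-s)Z_0+sZ_1+e-se_1.
\]
The map $Z$ is a diffeomorphism of $\R^3$, and $T(s)\ge\min\{T_0,T_1\}$. So for small $\delta$ we have
\[
(w,\theta)=(U(s),T(s))+G_1(s,e,e_1),\qquad(T(s)/\theta)^\ell=1+G_2(s,e,e_1),
\]
where $G_1,G_2$ are smooth and vanish when $e=e_1=0$. Integrating the second identity gives
\[
I\,F(s(x))=x+\int_0^xG_2(s,e,e_1)\,dx'.
\]
The integrands for the two triples differ by at most $C\Delta+C\delta\sup|s-\tilde s|$. Taking $x=1$ bounds $|I-\tilde I|$ by a quantity of this form. Since $F'$ is bounded below, the same bound then holds for $\sup|s-\tilde s|$. For small $\delta$ both are at most $C\Delta$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
By Lemma \ref{rough}, for small $\ep$ we may apply Lemma \ref{linear} to \eqref{req}, with $z=r$ and $Y=X'$. Lemma \ref{gain}(i) gives
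\begin{equation}\label{bil}
\|Q(g,h)\|_{m-\gamma}\le C\|g\|_m\|h\|_m,
\end{equation}
and Taylor's formula gives $\|S_i\|_m\le C|\zeta_i|^2$. Hence $\mathcal N\le C(\mathcal N^2+|J|)$. Since $\mathcal N\to0$ and $|J|\le C\ep$, this proves \eqref{N}.

Put $\rho=p/\theta$, $w=(w_2,w_3)$ and $V=(\xi,v_\perp-w)/\sqrt\theta$. Because $p$ is constant,
\[
\xi\partial_y\M=\M\Big(\frac{\theta'}{\sqrt\theta}A_1(V)+w_2'A_2(V)+w_3'A_3(V)\Big),\qquad\cL_\M[\hat A_j(V)]=\rho\,\theta^{\gamma/2}A_j(V).
\]
Since $\int\xi r=0$ and $J[r]=(\Pi,E)$, we also have
\[
\int A_1(V)\,r\,dv=\theta^{-3/2}(E-w\cdot\Pi),\qquad\int(A_2,A_3)(V)\,r\,dv=\theta^{-1}\Pi.
\]
By the rotational and reflection symmetry of $\cL$, the matrix $\int\hat A_iA_jM$ is $\mathrm{diag}(\kappa_0,\mu_0,\mu_0)$. We test \eqref{req} with
\[
\Psi=\rho^{-1}\big(\hat A_2,\ \hat A_3,\ \sqrt\theta\hat A_1+w_2\hat A_2+w_3\hat A_3\big)(V).
\]
By Lemma \ref{CE}, $\Psi$ and its first two derivatives in $X$ are bounded by a power of $\vv$. We take $m$ much larger than that power. The result is the exact identity
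\[
\frac d{dy}Z(w,\theta)=-\theta^{-\ell}J+\int\Psi\,\big(Q(r,r)-\xi\partial_yr\big)\,dv.
\]
Regard $(w,\theta)$ as a function of $x=\ep y$, and take $\hat J=J/\ep$. After an integration by parts, the defects are
\begin{equation}\label{defect}
\begin{split}
e(\ep y)&=Z(w,\theta)\big|_{y=0}-Z_0-\Big[\int\xi\Psi r\,dv\Big]_0^y+\int_0^y\!\!\int\big(\xi r\,(X'\cdot\nabla)\Psi+\Psi\,Q(r,r)\big)\,dv\,dy',\\
e_1&=e(1)+Z_1-Z(w,\theta)\big|_{y=L}.
\end{split}
\end{equation}
They are at most $C(\mathcal N+L\mathcal N^2)\le C\ep$. Lemma \ref{stable}, with $(\bar w,\bar\theta,\bar J)$ as the second triple, gives \eqref{macro}.
\end{proof}

\begin{proof}[Proof of Theorem A]
We may assume that $m$ is large. For $\ep_1\le\ep\le1$, the estimates follow from $f\le\Phi$ and the lower bound on the density. For $\ep\le\ep_1$, the mass condition reads
\begin{equation}\label{mass}
p\int_0^1\theta^{-1}dx+\iint r\,dv\,dx=1.
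\end{equation}
With Theorem \ref{apriori} it gives $p=\bar p+O(\ep)$, and \eqref{A1} follows. The bulk velocity is $u=(0,u_\perp)$ with $u_\perp=\bar w+O(\ep)$. The two fluxes in \eqref{A2} are $E-u_\perp\cdot\Pi$ and $\Pi$. So \eqref{A2} follows from $J=\ep\bar J+O(\ep^2)$.
\end{proof}

\section{Existence and uniqueness}

We now prove Theorem B. The barrier is a super-solution only when $\cK(g)$ is bounded, and the frozen equation need not preserve such a bound. We therefore modify the frozen problem as $\cK(g)$ grows: first the two walls are made equal, and then the collisions are switched off. Theorem \ref{apriori} will show that neither modification is active at a fixed point.

For $\tau\in[0,1]$, give the right wall the data $(U_0,T_0)+\tau(U_1-U_0,T_1-T_0)$. Let $W_1^\tau$ be its Maxwellian and let $(\bar w^\tau,\bar\theta^\tau)$ be the corresponding solution of \eqref{NS}. For $a>0$ put
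\[
N_{\tau,a}=M_{(a\sqrt{2\pi T_0},\,\bar w^\tau(x),\,\bar\theta^\tau(x))}.
\]
Choose $0<a_-<a_+$ so that, for all $\tau$, the mass of $N_{\tau,a_-}$ is at most $\frac12$ and the mass of $N_{\tau,a_+}$ is at least $2$. Then choose $K_0\ge a_+$ so that
\begin{equation}\label{K0}
\cK(N_{\tau,a})\le K_0-1\qquad\text{for all }\tau\in[0,1],\ a\in[a_-,a_+].
\end{equation}
Let $\Phi$ be given by Theorem \ref{barrier} with $K=K_0+2$, for all these wall data at once. By Lemma \ref{gain}(i), $Q^+(\Phi,\Phi)+\nu_\Phi\Phi\le C_*\vv^\gamma\varphi_q$ for some $C_*$. Define
\[
\mathcal E=\big\{g\in L^2((0,1)\times\R^3)\ \big|\ 0\le g\le\Phi,\ \ \ep|\xi\partial_xg|\le C_*\vv^\gamma\varphi_q\big\}.
\]
This set is nonempty, closed, bounded and convex. Write $[t]_c^d$ for the point of $[c,d]$ nearest to $t$. For $g\in\mathcal E$ set
\begin{align*}
\tau&=[K_0+1-\cK(g)]_0^1,&c_0&=\Big[a_0[g]+1-\iint g\Big]_{a_-}^{a_+},\\
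\lambda&=[K_0+2-\cK(g)]_0^1,&c_1&=\min\{a_1[g],K_0+2\}.
\end{align*}
Let $\mathcal Tg$ be the solution $f$ of the linear problem
\begin{equation}\label{T}
\ep\,\xi\,\partial_xf+\lambda\nu_gf=\lambda Q^+(g,g),\qquad f(0)|_{\xi>0}=c_0W_0,\qquad f(1)|_{\xi<0}=c_1W_1^\tau.
\end{equation}

\begin{lem}\label{fixed}
For every $\ep>0$, the map $\mathcal T$ has a fixed point in $\mathcal E$.
\end{lem}

\begin{proof}
The entering values in \eqref{T} are at most $\Phi$. If $\lambda>0$, then $\cK(g)\le K_0+2$, so $\Phi$ is a super-solution by Theorem \ref{barrier}(1). If $\lambda=0$, it is trivially one. Thus $0\le\mathcal Tg\le\Phi$, and the equation shows that $\mathcal Tg\in\mathcal E$.

The elements of $\mathcal E$ are equicontinuous as maps from $[0,1]$ to $L^2(\R^3)$, because
\[
|g(x,v)-g(x',v)|\le\min\Big\{\Phi,\ \frac{C_*|x-x'|}{\ep|\xi|}\vv^\gamma\varphi_q\Big\}.
\]
Let $g_n\rightharpoonup g$ in $\mathcal E$. Then $g_n(x_n)\rightharpoonup g(x)$ whenever $x_n\to x$. Hence $\int\vv^2g_n$ and $\int\nu_{g_n}g_n$ converge uniformly in $x$, and the four parameters $\tau,\lambda,c_0,c_1$ converge. By Lemma \ref{weak}, $\nu_{g_n}$ and $Q^+(g_n,g_n)$ converge pointwise. The explicit solution formula for \eqref{T} and dominated convergence now give $\mathcal Tg_n\to\mathcal Tg$ in $L^2$. So $\mathcal T$ is continuous and compact, and Schauder's theorem applies.
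\end{proof}

\begin{proof}[Proof of Theorem B]
\noindent{\bf Step 1.} We prove existence for small $\ep$.

Let $f=\mathcal Tf$, so that $\ep\xi\partial_xf=\lambda Q(f,f)$. If $\lambda>0$, then $a_1[f]\le\cK(f)\le K_0+2$. If $\lambda=0$, then $a_1[f]=c_0\le K_0$. In both cases $c_1=a_1[f]$. The mass flux therefore vanishes at $x=1$, hence everywhere, and so $c_0=a_0[f]$. Thus $f$ satisfies the diffuse boundary conditions for the wall data indexed by $\tau$.

Suppose that $\tau=0$. The walls are then equal, and Lemma \ref{entropy} gives $\lambda Q(f,f)=0$. So $f$ does not depend on $x$, and $f=c_0W_0=N_{0,c_0}$. By \eqref{K0} this forces $\tau=1$, a contradiction.

Hence $\tau>0$, which means that $\cK(f)<K_0+1$ and $\lambda=1$. We can now apply Theorem \ref{apriori} with $K=K_0+1$. The bound on $\zeta_0$ gives $p=c_0\sqrt{2\pi T_0}+O(\ep)$, so
\[
\|f-N_{\tau,c_0}\|_m\le C\ep,
\]
with $C$ independent of $\tau$. For small $\ep$, \eqref{K0} then gives $\cK(f)\le K_0$. Thus $\tau=1$ and $f$ solves \eqref{main}.

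Finally, $c_0=[c_0+1-\iint f]_{a_-}^{a_+}$. If $\iint f<1$, then $c_0=a_+$, and so $\iint f\ge2-C\ep$. If $\iint f>1$, then $c_0=a_-$, and so $\iint f\le\frac12+C\ep$. Both are impossible for small $\ep$. Hence $f$ has mass one, and $f\le\Phi$.

\smallskip
\noindent{\bf Step 2.} We prove uniqueness.

Let $f$ and $\tilde f$ be $K$-admissible solutions with mass one. Both satisfy \eqref{N}. Put
\[
d=\sup|X-\tilde X|+\ep^{-1}|J-\tilde J|,\qquad
\mathcal D=\|r-\tilde r\|_m+\sup|X'-\tilde X'|+|\zeta_0-\tilde\zeta_0|+|\zeta_1-\tilde\zeta_1|.
\]
Subtracting the two copies of \eqref{req}, we see that $z=r-\tilde r$, $Y=X'-\tilde X'$ and $\zeta_i-\tilde\zeta_i$ satisfy \eqref{zeq} with
\[
S=-\xi\tilde X'\cdot(\nabla\M-\nabla\tilde\M)+\mathsf L_{\M-\tilde\M}\,\tilde r+Q(r,r)-Q(\tilde r,\tilde r).
\]
By \eqref{N} and \eqref{bil}, $\|S\|_{m-\gamma}\le C\ep(d+\mathcal D)$. The entering values of $r$ equal $\zeta_i\cdot\int_0^1\nabla M_{X(iL)+t\zeta_i}\,dt$, and similarly for $\tilde r$. So $\|S_i\|_m\le C\ep(d+\mathcal D)$ as well. Also $|J[z]|\le\ep d$. For small $\ep$, Lemma \ref{linear} gives
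\[
\mathcal D\le C\ep d.
\]
Next we subtract the two copies of \eqref{defect}. The boundary terms differ by at most $C(\mathcal D+\ep d)$. The integrals in $y$ differ by at most $CL\ep(\mathcal D+\ep d)$, where we use the bound on the second derivatives of $\Psi$. Since $L\ep=1$, Lemma \ref{stable} gives
\[
\sup|(w,\theta)-(\tilde w,\tilde\theta)|+\ep^{-1}|J-\tilde J|\le C\ep d.
\]
Then \eqref{mass} gives $|p-\tilde p|\le C\ep d$. Altogether $d\le C\ep d$. For small $\ep$ we conclude that $d=\mathcal D=0$, that is, $f=\tilde f$.
\end{proof}

\section{Hydrodynamic limit, existence and uniqueness with Maxwell's boundary condition}

This last section proves Theorem C. Fix $\alpha\in(0,1]$ and write $\check v=(-\xi,v_\perp)$. For entering velocities at a wall, put
\[
\mathcal Bz(v)=\alpha^{-1}\big(z(v)-(1-\alpha)z(\check v)\big).
\]
Maxwell's boundary condition is $\mathcal Bf=a_i[f]W_i$ at $x=i$, for $i=0,1$.

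\begin{proof}[Proof of Theorem C]
In Sections 2--4, replace the entering values of each function $z$ by $\mathcal Bz$. The boundary conditions were used in four ways, which we check in turn.

\smallskip
\noindent{\bf Step 1.} The comparison principle remains valid for barriers that are even in $\xi$, as all of ours are. Suppose that the differential inequality holds for $v$ and $\check v$, and that $\mathcal Bz\le\Phi$ at the walls. Let $d$ be the supremum of $z-\Phi$ over the interval and over these two velocities. If $d>0$, the entering values of $z$ are at most $\Phi+(1-\alpha)d$. The original principle then gives $d\le(1-\alpha)d$, which is impossible.

\smallskip
\noindent{\bf Step 2.} The wall inequalities in Lemma \ref{entropy} and in \eqref{I0} remain valid. Each has the form $\int\xi\,\eta(v,z(v))\,dv\le0$ at $y=0$. Here $\eta\ge0$ is even in $\xi$, convex in $z$, and satisfies $\eta(v,\mathcal Bz(v))=0$ for $\xi>0$. Convexity gives $\eta(v,z(v))\le(1-\alpha)\eta(\check v,z(\check v))$ for $\xi>0$, which implies the inequality. The other wall is symmetric.

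\smallskip
\noindent{\bf Step 3.} The mass flux still vanishes. The operator $\mathcal B$ is bounded in our norms, is weakly continuous, and fixes functions that are even in $\xi$. Thus \eqref{req} holds with $\mathcal Br$ in the boundary condition, and the estimates for $\zeta_i$ are unchanged. This proves Theorem \ref{apriori}, Theorem A and uniqueness.

\smallskip
\noindent{\bf Step 4.} In \eqref{T}, the two entering values for the pair $v,\check v$ now solve a $2\times2$ linear system. Its determinant is at least $1-(1-\alpha)^2$, so $\mathcal T$ is well defined and Lemma \ref{fixed} holds. At a fixed point with $\lambda=0$, the function $f$ does not depend on $x$, and
\[
a_0[f]=(1-\alpha)a_1[f]+\alpha c_1\le a_1[f],\qquad a_1[f]=(1-\alpha)a_0[f]+\alpha c_0.
\]
Hence $a_1[f]\le c_0\le K_0$. As before, it follows that $c_i=a_i[f]$ at every fixed point. If $\tau=0$, then $f$ is again independent of $x$ and $c_0=c_1$. Step 1, applied to $\pm(f-c_0W_0)$, gives $f=c_0W_0$. The rest of the existence proof is unchanged.
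\end{proof}

\end{document}
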